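\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\OO{{\mathcal O}}
\def\CE{{\mathcal E}}
\def\CX{{\mathcal X}}
\def\CY{{\mathcal Y}}
\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\cl}{\operatorname{cl}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title[Dual Complexes That Are Manifolds]{Parallel Forms and the Topology of Dual Complexes That Are Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

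\begin{abstract}
We determine, up to rational homotopy, the closed simply connected PL manifolds that occur as dual complexes of projective semistable degenerations. They are exactly the products of spheres and complex projective spaces. The restriction holds in every dimension and every characteristic, with no assumption on the canonical class. We prove it by representing each cohomology class of the dual complex by a form that is parallel for a natural affine structure, and then showing that the parallel forms are the invariants of a group generated by transvections.
\end{abstract}

\maketitle

\section{Introduction}

Let $\CX$ be a projective semistable degeneration over a discrete valuation ring. The way in which the components of its special fiber meet is recorded by a finite cell complex $\Delta$, the dual complex. This complex is a deformation retract of the Berkovich space of the general fiber \cite{Be}, and its cohomology is the weight zero part of the cohomology of that fiber. It is a basic problem to decide which spaces arise in this way. Every finite connected graph does. Koll\'ar \cite{Ko} showed that every finite simplicial complex is the dual complex of a projective variety with simple normal crossings, but such a variety need not be a special fiber. In \cite{C1}, Cartwright proved that if the dual complex of a degeneration of surfaces is a closed $2$-manifold, then its Euler characteristic is nonnegative. One is thus led to ask which manifolds of higher dimension are dual complexes. We answer this question, up to rational homotopy, for simply connected manifolds.

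The familiar examples come from complex varieties with trivial canonical class, which the Beauville--Bogomolov theorem splits, after a finite cover, into tori, Calabi--Yau factors and hyperk\"ahler factors. The dual complex of a minimal model of a maximal degeneration has the rational homology of a sphere in the Calabi--Yau case \cite{NX, KX}, and of a complex projective space in the hyperk\"ahler case \cite{KLSV}; see also \cite{BM}. The proofs compare weight zero classes with holomorphic forms, whose algebra is known in advance. This method is not available for an arbitrary general fiber, which may well be of general type.

Our main result, Theorem~\ref{thm:main}, says that nothing else can happen. If $\Delta$ is a closed simply connected PL manifold, then there is an isomorphism of graded algebras
$$H^*(\Delta,\QQ)\cong H^*\bigl(S^{k_1}\times\dots\times S^{k_a}\times \CC\PP^{m_1}\times\dots\times\CC\PP^{m_b},\QQ\bigr),$$
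and $\Delta$ has the rational homotopy type of this product. The base may have equal or mixed characteristic, and the dimension of $\Delta$ may be smaller than that of the fibers. Conversely, Theorem~\ref{thm:realize} shows that every such product is a dual complex. It follows, for instance, that no PL triangulation of $\CC\PP^2\#\CC\PP^2$, of $\HH\PP^2$, or of the flag manifold of $\CC^3$ is a dual complex. In dimension four at most four simply connected homeomorphism types remain (Corollary~\ref{cor:four}). Finite fundamental groups reduce to the simply connected case. We do not classify the examples with infinite fundamental group, and our method gives no information about torsion.

The proof uses an affine structure on $\Delta$ outside codimension two, defined by intersection numbers on the special fiber. Our first tool is an inner product on the cochains of $\Delta$, which extends to all degrees the volume pairing of Helm and Katz \cite{HK}. By the Hodge index theorem, a cocycle that is harmonic for this inner product is a parallel form (Proposition~\ref{prop:onto}). A second application of the Hodge index theorem restricts the holonomy around a face of codimension two (Proposition~\ref{prop:local}). As a result, the parallel forms are the invariants of a group generated by transvections. We do not know that this group is reductive, but Luna's slice theorem allows us to enlarge it to a reductive group without losing any cohomology. By a theorem of McLaughlin \cite{Mc}, the enlarged group is a product of special linear and symplectic groups. These account for the spheres and the projective spaces respectively.

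Several of these steps have close relatives in the literature. The affine structure is a weighted version of the one in Cartwright's tropical complexes \cite{C2}, where the Hodge index theorem is also imposed in codimension two. For Calabi--Yau varieties it goes back to Kontsevich--Soibelman \cite{KS} and Gross--Siebert \cite{GS}. Our use of harmonic cochains follows the method of Garland \cite{Ga}, and is an elementary case of the Laplacian argument of Guill\'en and Navarro Aznar \cite{GN}. Liu \cite{Li} studies the corresponding map from tropical forms to the cohomology of a Berkovich space. The passage to a reductive group is a concrete instance of the reductive envelopes of Andr\'e, Kahn and O'Sullivan \cite{AK}.

Other restrictions on these spaces have been obtained from hypotheses on the variety rather than on the complex. De Fernex, Koll\'ar and Xu \cite{dFKX} proved that degenerations of rationally connected complex varieties have contractible dual complexes, and Burke \cite{Bu} has extended this to rationally connected fibrations. Hiatt, Simpson, Wang and Wu \cite{HSWW} determine the sign of the Euler characteristic for a class of subvarieties of tropical abelian varieties.

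\section{Semistable Degenerations}

We first fix notation and collect the intersection theory that we need. Throughout, $\OO$ is a discrete valuation ring with algebraically closed residue field, of any characteristic.

\begin{defn}
A {\em degeneration} is a regular scheme $\CX$, flat and projective over $\OO$, whose special fiber is a connected reduced divisor with simple normal crossings.
\end{defn}

Let $n$ be the dimension of the special fiber, and let $X_v$ denote its irreducible components. A {\em stratum} is a connected component of an intersection of some of the $X_v$. The {\em dual complex} $\Delta$ has a vertex $v$ for each $X_v$, and a $p$-simplex $\tau$ for each stratum $X_\tau$ of dimension $n-p$. The simplex $\rho$ is a face of $\tau$ when $X_\tau\subseteq X_\rho$. The vertices of a simplex are distinct, although two simplices may have the same vertices. We write $\rho\prec\tau$ if $\rho$ is a face of $\tau$ of codimension one.

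Let $L_v$ be the line bundle $\OO_{\CX}(X_v)$, and fix an ample line bundle $H$ on $\CX$. For $\QQ$-divisor classes $Z_1,\dots,Z_j$ on a stratum $X_\tau$ of dimension $m\geq j$, set
$$\<Z_1,\dots,Z_j\>_\tau=Z_1\cdots Z_j\cdot H^{m-j}.$$
The {\em weight} of $\tau$ is the degree $w_\tau=H^m\cdot X_\tau$, a positive integer.

\begin{lemma}\label{lemma:rules}
Let $\rho$ be a simplex of $\Delta$ with $\dim X_\rho\geq 1$.
\begin{enumerate}
\item The $X_\tau$ with $\rho\prec\tau$ are smooth divisors on $X_\rho$. Two distinct ones, $X_\tau$ and $X_{\tau'}$, meet transversely in the disjoint union of the $X_\sigma$ with $\tau\prec\sigma$ and $\tau'\prec\sigma$.
\item If $\rho\prec\tau$, and $v$ is the vertex of $\tau$ outside $\rho$, then the normal bundle of $X_\tau$ in $X_\rho$ is the restriction of $L_v$.
\item We have
$$\sum_{v\in\rho}\<L_v\>_\rho+\sum_{\rho\prec\tau}w_\tau=0.$$
\end{enumerate}
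\end{lemma}
\begin{proof}
For $v\notin\rho$, the divisor $X_v$ meets $X_\rho$ transversely, in the disjoint union of those $X_\tau$ for which $\rho\prec\tau$ and $v\in\tau$. Together with the normal crossings condition, this gives (1) and (2). The divisor $\sum_v X_v$ is principal, so $\sum_v\<L_v\>_\rho=0$, where $v$ runs over all vertices of $\Delta$. This is (3).
\end{proof}

The only other fact we use about the strata is the Hodge index theorem, in the following form.

\begin{thm}[\cite{SGA6}, Exp.~XIII, \S 7]\label{thm:HIT}
Let $Y$ be a smooth connected projective variety of dimension $m\geq 2$ over an algebraically closed field, let $H$ be ample, and let $Z$ be a $\QQ$-divisor with $Z\cdot H^{m-1}=0$. Then $Z^2\cdot H^{m-2}\leq 0$, with equality if and only if $Z$ is numerically trivial.
\end{thm}

\section{Parallel Forms}\label{sec:parallel}

In this section and the next two, $\Delta$ is the dual complex of a degeneration, and we assume that $\Delta$ is a closed PL manifold of dimension $d\geq 2$. By this we mean that its barycentric subdivision is a combinatorial manifold. Note that $d\leq n$. We call the $d$-simplices {\em facets} and the $(d-1)$-simplices {\em ridges}. Each ridge lies in exactly two facets. The {\em dual graph} has a vertex for each facet and an edge for each ridge.

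For a simplex $\sigma$, let $\QQ^\sigma$ be the vector space with a basis vector $e_v$ for each vertex of $\sigma$. Let $h:\QQ^\sigma\rightarrow\QQ$ be the sum of the coordinates. Its kernel $V_\sigma$ is the rational tangent space of $\sigma$.

Let $\tau$ be a ridge, let $\sigma$ and $\sigma'$ be the facets containing it, and let $u$ and $u'$ be their vertices outside $\tau$. Define an isomorphism $\phi:\QQ^\sigma\rightarrow\QQ^{\sigma'}$ by requiring that it be the identity on $\QQ^\tau$ and that
\begin{equation}\label{eq:glue}
w_\sigma\,\phi(e_u)+w_{\sigma'}\,e_{u'}+\sum_{v\in\tau}\<L_v\>_\tau\, e_v=0.
\end{equation}
Exchanging $\sigma$ and $\sigma'$ replaces $\phi$ by its inverse. By Lemma~\ref{lemma:rules}(3), $\phi$ preserves $h$, so it carries $V_\sigma$ to $V_{\sigma'}$. Composing these maps, we can transport vectors along any path in the dual graph.

Fix a facet, and let $V$ be its tangent space. Transport along closed paths defines a subgroup $\Gamma$ of $\GL(V)$, the {\em holonomy group}.

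\begin{defn}
A {\em parallel $p$-form} on $\Delta$ is a collection of elements $\alpha_\sigma$ of $\bigwedge^pV_\sigma^*$, one for each facet, such that $\phi^*\alpha_{\sigma'}=\alpha_\sigma$ at every ridge.
\end{defn}

The parallel forms make up a graded algebra $F$. Since the dual graph is connected, we may identify $F$ with the algebra of invariants $(\bigwedge V^*)^\Gamma$.

Recall that Sullivan's algebra $A_{PL}(\Delta)$ consists of the compatible collections of polynomial differential forms, with rational coefficients, on the simplices of $\Delta$. Integration identifies its cohomology with $H^*(\Delta,\QQ)$ as a graded algebra \cite[\S 7]{Su}.

\begin{lemma}\label{lemma:cl}
The algebra $F$ is a subalgebra of $A_{PL}(\Delta)$ consisting of closed forms. In particular there is a homomorphism of graded algebras
$$\cl:F\rightarrow H^*(\Delta,\QQ).$$
\end{lemma}
\begin{proof}
We regard $\alpha_\sigma$ as a differential form on $\sigma$ with constant coefficients. Let $\rho$ be any simplex. Because $\Delta$ is a manifold, any two facets containing $\rho$ are joined by a path in the dual graph that crosses only ridges containing $\rho$. Transport along such a path is the identity on $V_\rho$. Hence the restriction of $\alpha_\sigma$ to $\rho$ is the same for all facets $\sigma$ containing $\rho$.
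\end{proof}

\section{The Volume Pairing}

We now show that $\cl$ is surjective. For $1\leq p\leq d$, we give the space of rational simplicial $p$-cochains the positive definite inner product
$$(\alpha,\beta)=\sum_{\dim\tau=p}w_\tau\,\alpha(\tau)\beta(\tau).$$
When $p=n$ all the weights are one, and this is the volume pairing of \cite{HK}. We call a cocycle {\em harmonic} if it is orthogonal to all coboundaries. Every class in $H^p(\Delta,\QQ)$ has a harmonic representative.

Choose an ordering of the vertices of each $(p-1)$-simplex $\rho$. If $\alpha$ is a $p$-cochain and $\rho\prec\tau$, let $\alpha(\rho;\tau)$ be the value of $\alpha$ on $\tau$, oriented by listing the vertices of $\rho$ first. We attach to $\alpha$ the divisors
$$D_\rho=\sum_{\rho\prec\tau}\alpha(\rho;\tau)\,X_\tau$$
on the strata $X_\rho$.

\begin{lemma}\label{lemma:bochner}
Suppose that $p\leq n-1$. For every $p$-cochain $\alpha$, we have
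$$\sum_{\dim\rho=p-1}\<D_\rho,D_\rho\>_\rho=-\sum_{\dim\sigma=p+1}w_\sigma\,\delta\alpha(\sigma)^2.$$
\end{lemma}
\begin{proof}
We expand the left hand side. By parts (2) and (3) of Lemma~\ref{lemma:rules}, the self-intersections of a fixed $X_\tau$ contribute
$$\alpha(\tau)^2\sum_{v\in\tau}\<L_v\>_\tau=-\alpha(\tau)^2\sum_{\tau\prec\sigma}w_\sigma.$$
By part (1), the remaining terms are also sums over $(p+1)$-simplices.

Fix such a simplex $\sigma=[v_0,\dots,v_{p+1}]$. Let $\tau_i$ be the face omitting $v_i$, and set $a_i=(-1)^i\alpha(\tau_i)$, so that $\delta\alpha(\sigma)=\sum a_i$. For $i<j$, let $\rho$ be the face omitting $v_i$ and $v_j$. The product $\alpha(\rho;\tau_i)\alpha(\rho;\tau_j)$ does not depend on the ordering of $\rho$. With the induced ordering it is
$$(-1)^{p-j+1}\alpha(\tau_i)\cdot(-1)^{p-i}\alpha(\tau_j)=-a_ia_j.$$
The total contribution of $\sigma$ is therefore
$$-w_\sigma\Bigl(\sum_i a_i^2+2\sum_{i<j}a_ia_j\Bigr)=-w_\sigma\,\delta\alpha(\sigma)^2.$$
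\end{proof}

\begin{cor}\label{cor:trivial}
If $\alpha$ is a harmonic $p$-cocycle, then every $D_\rho$ is numerically trivial.
\end{cor}
\begin{proof}
Pairing $\alpha$ with the coboundary of the indicator function of $\rho$ shows that
$$\<D_\rho\>_\rho=\sum_{\rho\prec\tau}w_\tau\,\alpha(\rho;\tau)=0.$$
If $p=n$, then $X_\rho$ is a curve and we are done. Otherwise Theorem~\ref{thm:HIT} gives $\<D_\rho,D_\rho\>_\rho\leq 0$ for all $\rho$. These numbers have sum zero by Lemma~\ref{lemma:bochner}. Thus each is zero, and the equality case of Theorem~\ref{thm:HIT} applies.
\end{proof}

\begin{prop}\label{prop:onto}
Every class in $H^*(\Delta,\QQ)$ is represented by a parallel form.
\end{prop}
\begin{proof}
This is clear in degree zero. Let $\alpha$ be a harmonic $p$-cocycle with $p\geq 1$. For each facet $\sigma$, define an alternating $(p+1)$-form $\tilde\alpha_\sigma$ on $\QQ^\sigma$ by letting $\tilde\alpha_\sigma(e_{v_0},\dots,e_{v_p})$ be the value of $\alpha$ on the face $[v_0,\dots,v_p]$ of $\sigma$. The cocycle condition says that $h\wedge\tilde\alpha_\sigma=0$, so $\tilde\alpha_\sigma$ is divisible by $h$. Hence the $p$-form on $V_\sigma$ given by
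$$\alpha_\sigma(x_1,\dots,x_p)=\tilde\alpha_\sigma(e,x_1,\dots,x_p),\qquad h(e)=1,$$
does not depend on $e$. Its integral over any $p$-face of $\sigma$ is $1/p!$ times the value of $\alpha$ on that face. It thus suffices to show that the $\alpha_\sigma$ define a parallel form.

Let $\tau,\sigma,\sigma',u,u'$ be as in \eqref{eq:glue}. Since $\phi$ preserves $h$, it is enough to check that $\phi^*\tilde\alpha_{\sigma'}=\tilde\alpha_\sigma$. The two sides agree on $\QQ^\tau$. It remains to compare them on $(e_\rho,e_u)$, where $\rho$ is a $(p-1)$-face of $\tau$ and $e_\rho$ is the ordered list of its basis vectors. By \eqref{eq:glue}, the required equality is
\begin{equation}\label{eq:balance}
w_\sigma\,\tilde\alpha_\sigma(e_\rho,e_u)+w_{\sigma'}\,\tilde\alpha_{\sigma'}(e_\rho,e_{u'})+\sum_{v\in\tau\setminus\rho}\<L_v\>_\tau\,\tilde\alpha_\sigma(e_\rho,e_v)=0.
\end{equation}

We compute the restriction of $D_\rho$ to $X_\tau$. Suppose $\rho\prec\kappa$, and let $v$ be the vertex of $\kappa$ outside $\rho$. If $\kappa$ is a face of $\tau$, then the class of $X_\kappa$ restricts to $L_v$. Otherwise $X_\kappa$ meets $X_\tau$ transversely, in the union of those strata among $X_\sigma$ and $X_{\sigma'}$ that it contains. The left hand side of \eqref{eq:balance} is therefore $\<D_\rho|_{X_\tau}\>_\tau$, and this vanishes by Corollary~\ref{cor:trivial}.
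\end{proof}

Given a nonzero $\mu$ in $\bigwedge^dV^*$, we define the {\em wedge pairing} of two elements $\alpha,\beta$ of $\bigwedge V^*$ to be the coefficient of $\mu$ in $\alpha\wedge\beta$. It is invariant under $\SL(V)$.

\begin{cor}\label{cor:rank}
Suppose that $\Delta$ is orientable. Then $\Gamma$ lies in $\SL(V)$, the class $\cl(\mu)$ is nonzero, and the restriction of the wedge pairing to $F$ has rank $\dim H^*(\Delta,\QQ)$.
\end{cor}
\begin{proof}
A generator of $H^d(\Delta,\QQ)$ is represented by a parallel $d$-form. This is a nonzero multiple of $\mu$, which proves the first two claims. Up to a nonzero scalar, the wedge pairing on $F$ is then the pullback of the cup product pairing under the surjection $\cl$. The cup product pairing is nondegenerate by Poincar\'e duality.
\end{proof}

\begin{rem}
In the weight spectral sequence, the cochains for which all the $D_\rho$ are numerically trivial give the piece of weight $2p$ of the $p$th cohomology of the general fiber. Corollary~\ref{cor:trivial} says that the $p$th power of the monodromy operator maps this piece onto the piece of weight zero. For $p=n$, the description of this map by the volume pairing is due to Helm and Katz \cite{HK}. The argument above does not assume the weight-monodromy conjecture.
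\end{rem}

\section{Holonomy in Codimension Two}

The link of a $(d-2)$-simplex $\eta$ is a circle. The facets and ridges containing $\eta$ thus form a cycle in the dual graph, which we call the {\em meridian} of $\eta$. We next determine the possible holonomies around such a cycle. Recall that a {\em transvection} is a unipotent linear map $t$ for which $t-1$ has rank one.

\begin{prop}\label{prop:local}
Suppose that $\Delta$ is orientable. Let $\sigma$ be a facet containing $\eta$, and let $g$ be the automorphism of $V_\sigma$ given by transport around the meridian of $\eta$. Then one of the following holds:
\begin{enumerate}
\item $g$ is the identity or a transvection;
\item there is a $g$-stable decomposition $V_\sigma=U\oplus P$, where $g$ is trivial on $U$, $\dim P=2$, and $g$ fixes no nonzero vector of $P$;
\item there is a $g$-stable decomposition $V_\sigma=U\oplus P$, where $g$ is trivial on $U$, $\dim P=3$, and $g$ is a single unipotent Jordan block on $P$.
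\end{enumerate}
\end{prop}
\begin{proof}
The map $g$ has determinant one, and is the identity on the subspace $V_\eta$ of codimension two. If $1$ is not an eigenvalue of $g$ on $V_\sigma/V_\eta$, then (2) holds with $U=V_\eta$ and $P=(g-1)V_\sigma$. Otherwise $g$ is unipotent and $g-1$ has rank at most two. Then (1) or (3) holds, unless $g$ has two Jordan blocks of size two. In that case the kernel of $g-1$ equals $V_\eta$ and contains the image, so $g$ is trivial on $V_\sigma/V_\eta$. It therefore suffices to show that if $g$ is trivial on
$$V_\sigma/V_\eta=\QQ^\sigma/\QQ^\eta,$$
then $g-1$ has rank at most one. We prove this for the action on all of $\QQ^\sigma$.

Label the ridges and facets containing $\eta$ as $\tau_i$ and $\sigma_i$, for $i\in\ZZ/r$, so that $\sigma_i$ contains $\tau_i$ and $\tau_{i+1}$, and $\sigma_0=\sigma$. Let $u_i$ be the vertex of $\tau_i$ outside $\eta$, and let $C_i$ be the divisor $X_{\tau_i}$ on $X_\eta$. Take a linear form on $\QQ^\sigma$ and transport it indefinitely around the meridian in both directions. It has constant values $a_v$ on the $e_v$ with $v\in\eta$, and successive values $x_i$, for $i\in\ZZ$, on the $e_{u_i}$. By \eqref{eq:glue}, these are determined by the recursion
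\begin{equation}\label{eq:recursion}
w_{\sigma_{i-1}}x_{i-1}+\<L_{u_i}\>_{\tau_i}x_i+w_{\sigma_i}x_{i+1}+\sum_{v\in\eta}a_v\<L_v\>_{\tau_i}=0.
\end{equation}
The linear form is fixed by $g$ if and only if $x_{i+r}=x_i$ for all $i$. For a periodic sequence, Lemma~\ref{lemma:rules} identifies the left hand side of \eqref{eq:recursion} with
$$\Psi(a,x)_i=\Bigl\langle\sum_{v\in\eta}a_vL_v+\sum_{j\in\ZZ/r}x_jC_j,\;C_i\Bigr\rangle_\eta.$$
(This includes the case $r=2$, in which $\<C_0,C_1\>_\eta=w_{\sigma_0}+w_{\sigma_1}$.) Thus the $g$-invariant linear forms are identified with the kernel of
$$\Psi:\QQ^{d-1}\oplus\QQ^r\rightarrow\QQ^r,$$
and those that vanish on $\QQ^\eta$ are identified with $K=\{z:\Psi(0,z)=0\}$.

Our assumption is that $\dim K=2$. We can therefore choose a nonzero $z\in K$ such that $Z=\sum z_iC_i$ satisfies $\<Z\>_\eta=0$. Since $z\in K$, we also have $\<Z,Z\>_\eta=0$. The stratum $X_\eta$ has dimension at least two, so $Z$ is numerically trivial by Theorem~\ref{thm:HIT}. It follows that $\sum_i z_i\Psi(a,x)_i=0$ for all $(a,x)$. Hence $\Psi$ is not surjective, and its kernel has dimension at least $d$. As $\QQ^\sigma$ has dimension $d+1$, the rank of $g-1$ is at most one.
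\end{proof}

The point of excluding two Jordan blocks of size two is the following consequence.

\begin{cor}\label{cor:product}
With $g$ as above, $g$ is a product of transvections of $V_\sigma$, each of which fixes every $g$-invariant element of $\bigwedge V_\sigma^*$.
\end{cor}
\begin{proof}
There is nothing to prove in case (1). In the other two cases the $g$-invariant forms are $\bigwedge U^*\otimes(\bigwedge P^*)^g$. In case (2), $(\bigwedge P^*)^g$ is $\bigwedge^0P^*\oplus\bigwedge^2P^*$. It is fixed by $\SL(P)$, which contains $g$ and is generated by transvections. In case (3), $g$ is a single Jordan block on each $\bigwedge^jP^*$, so it fixes exactly one line in each. The group of upper unitriangular matrices in a Jordan basis of $P$ contains $g$ and has a nonzero fixed vector in each $\bigwedge^jP^*$, so it fixes these lines pointwise. This group too is generated by transvections.
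\end{proof}

\section{Groups Generated by Transvections}

This section is pure invariant theory. Here $V$ is any $\QQ$-vector space of dimension $d$, and groups of matrices are groups of rational points unless they are called algebraic. The {\em root subgroup} of a transvection $t$ is $\{1+c(t-1):c\in\QQ\}$. We will use the following theorem of McLaughlin, which holds over every field with more than two elements.

\begin{thm}[\cite{Mc}]\label{thm:mcl}
Suppose $d\geq 2$. A subgroup of $\SL(V)$ that is generated by root subgroups and acts irreducibly on $V$ is either $\SL(V)$, or $\Sp(V,\omega)$ for a symplectic form $\omega$ on $V$.
\end{thm}

To reduce to the irreducible case we need a consequence of Luna's slice theorem. We include the argument because we need it over $\QQ$.

\begin{lemma}\label{lemma:luna}
Let $W$ be a finite dimensional representation of the algebraic group $\SL(V)$ over $\QQ$, and let $x\in W$. There is a $y\in W$ such that:
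\begin{enumerate}
\item every invariant polynomial on $W$ has the same value at $x$ and at $y$, and
\item the stabilizer of $y$ is a reductive algebraic group containing the stabilizer of $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over $\overline\QQ$, the closure of the orbit of $x$ contains a unique closed orbit $O$. By uniqueness, $O$ is defined over $\QQ$. It is smooth and affine, and the stabilizers of its points are reductive by Matsushima's criterion. Since $O$ is affine and $\SL(V)$ is linearly reductive, the tangent bundle of $O$ has an equivariant complement $N$ in $O\times W$, defined over $\QQ$. The equivariant map
$$\nu:N\rightarrow W,\qquad (y,\xi)\mapsto y+\xi,$$
is \'etale along the zero section, and maps the zero section isomorphically onto $O$.

Let $N_0$ be the set of $\overline\QQ$-points of $N$ whose orbit closure contains the zero section. By Luna's fundamental lemma \cite{Lu}, $\nu$ is, near $N_0$, the base change of an \'etale map of categorical quotients. In particular it maps $N_0$ bijectively onto the set of $\overline\QQ$-points of $W$ whose orbit closure contains $O$. So there is a unique $(y,\xi)\in N_0$ with $y+\xi=x$. Being unique, it is fixed by the Galois group and by the stabilizer of $x$. This shows that $y$ is rational and satisfies (2). Property (1) holds because $y$ lies in the closure of the orbit of $x$.
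\end{proof}

\begin{prop}\label{prop:invariants}
Let $\Gamma$ be a subgroup of $\SL(V)$, and let $F=(\bigwedge V^*)^\Gamma$. Suppose that every element of $\Gamma$ is a product of transvections that fix $F$ pointwise. Then there are a decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_s$, with $\dim V_i\geq 2$ for $i\geq 1$, and a subalgebra
$$A=\textstyle\bigwedge V_0^*\otimes A_1\otimes\dots\otimes A_s$$
of $F$, such that:
\begin{enumerate}
\item each $A_i\subseteq\bigwedge V_i^*$ is generated by a volume form or by a symplectic form on $V_i$, and
\item $\dim A$ is at least the rank of the wedge pairing on $F$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\alpha_1,\dots,\alpha_l$ be a basis of $F$. We apply Lemma~\ref{lemma:luna} to the point $x=(\alpha_1,\dots,\alpha_l)$ of $W=(\bigwedge V^*)^{l}$, and obtain a point $y=(\beta_1,\dots,\beta_l)$ with reductive stabilizer $R$. The wedge pairings of the entries are invariant polynomials on $W$. Hence the $\beta_i$ have the same Gram matrix as the $\alpha_i$.

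Let $G$ be the subgroup of $R(\QQ)$ generated by all the transvections in $R(\QQ)$, and set $A=(\bigwedge V^*)^G$. A transvection that fixes $F$ pointwise stabilizes $x$, and so lies in $R$. Thus $\Gamma\subseteq G$, and $A\subseteq F$. Since $A$ contains the $\beta_i$, its dimension is at least the rank of their Gram matrix. This proves (2).

The rational points of a connected linear algebraic group over $\QQ$ are Zariski dense. The Zariski closure of $R(\QQ)$ therefore has finite index in $R$, so $V$ is a semisimple $R(\QQ)$-module. As $G$ is normal in $R(\QQ)$, Clifford's theorem shows that $V$ is a semisimple $G$-module. Write $V=V_0\oplus V_1\oplus\dots\oplus V_s$, with $G$ trivial on $V_0$, and irreducible and nontrivial on each other summand.

A transvection in $G$ preserves all the summands, and so, for reasons of rank, is nontrivial on exactly one of them. It follows that $G=G_1\times\dots\times G_s$, where $G_i$ is generated by the transvections that are nontrivial on $V_i$. The group $G_i$ is irreducible on $V_i$ and trivial on the other summands. The root subgroup of a transvection $t$ lies in the Zariski closure of the group generated by $t$, and hence in $R(\QQ)$ whenever $t$ does. So $G_i$ is generated by root subgroups, and by Theorem~\ref{thm:mcl} it is $\SL(V_i)$ or $\Sp(V_i,\omega_i)$.

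The algebra $A$ is the tensor product of $\bigwedge V_0^*$ and the algebras $A_i=(\bigwedge V_i^*)^{G_i}$. By classical invariant theory, $A_i$ is spanned by $1$ and a volume form in the first case, and by the powers of $\omega_i$ in the second.
\end{proof}

\section{Cohomology of Dual Complexes}

We can now apply the preceding section to the holonomy group of a dual complex.

\begin{thm}\label{thm:main}
Let $\Delta$ be the dual complex of a degeneration over $\OO$. If $\Delta$ is a closed simply connected PL manifold, then there are integers $k_i\geq 2$ and $m_j\geq 1$ such that $\Delta$ has the rational cohomology algebra, and the rational homotopy type, of
$$S^{k_1}\times\dots\times S^{k_a}\times\CC\PP^{m_1}\times\dots\times\CC\PP^{m_b}.$$
\end{thm}
\begin{proof}
A point is the empty product, so we may assume that $d=\dim\Delta$ is at least two. Note that $\Delta$ is orientable. Let $V$, $\Gamma$ and $F$ be as in Section~\ref{sec:parallel}.

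The dual graph is the $1$-skeleton of the dual cell decomposition of $\Delta$, and the $2$-cells of this decomposition are attached along the meridians. Since $\Delta$ is simply connected, the fundamental group of the dual graph is generated by loops that follow a path to a meridian, go around it, and return along the same path. The holonomy of such a loop fixes $F$ pointwise. By Corollary~\ref{cor:product}, it is a product of transvections that fix $F$ pointwise. The same is then true of every element of $\Gamma$.

Let $A\subseteq F$ be the subalgebra given by Proposition~\ref{prop:invariants}. Each of its tensor factors satisfies Poincar\'e duality, with top class a volume form on the corresponding summand of $V$. Hence for every nonzero $\alpha\in A$ there is a $\beta\in A$ with $\alpha\wedge\beta=\mu$. Since $\cl(\mu)\neq 0$ by Corollary~\ref{cor:rank}, the homomorphism
$$\cl:A\rightarrow H^*(\Delta,\QQ)$$
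is injective. On the other hand, Proposition~\ref{prop:invariants}(2) and Corollary~\ref{cor:rank} give $\dim A\geq\dim H^*(\Delta,\QQ)$. Thus it is an isomorphism.

The degree one part of $A$ is $V_0^*$, so $V_0=0$. If $A_i$ is generated by a volume form in dimension $k$, it is isomorphic to $H^*(S^k,\QQ)$. If it is generated by a symplectic form in dimension $2m$, it is isomorphic to $H^*(\CC\PP^m,\QQ)$. This proves the statement about cohomology.

By Lemma~\ref{lemma:cl}, the algebra $A$ with zero differential maps quasi-isomorphically to $A_{PL}(\Delta)$, so $\Delta$ is formal. Products of spheres and complex projective spaces are also formal. Two simply connected formal finite complexes with isomorphic rational cohomology algebras have the same rational homotopy type \cite[\S 12]{Su}.
\end{proof}

In particular such a $\Delta$ has nonnegative Euler characteristic, has signature $0$ or $\pm1$, and satisfies $b_2(\Delta)\leq d/2$. The theorem also excludes manifolds that pass these numerical tests.

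\begin{ex}
For $m\geq 2$, the space $\HH\PP^m$ has $b_2=0$ and $b_4=1$, and its generator in degree four has nonzero square. No product as in Theorem~\ref{thm:main} has these properties. The flag manifold of $\CC^3$ has the Betti numbers of $S^2\times\CC\PP^2$ and of no other such product. Its only relation in degree four is $x^2+xy+y^2$, so no nonzero class of degree two has square zero. Hence none of these manifolds has a PL triangulation that is a dual complex.
\end{ex}

\begin{cor}\label{cor:four}
A closed simply connected PL $4$-manifold that is the dual complex of a degeneration is homeomorphic to $S^4$, $\CC\PP^2$, $S^2\times S^2$, or $\CC\PP^2\#\overline{\CC\PP^2}$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main}, the intersection form has rank at most one, or is indefinite of rank two. Up to sign, the unimodular forms of these kinds are the intersection forms of the four manifolds listed. By Freedman's theorem \cite{Fr}, a closed simply connected PL $4$-manifold is determined up to homeomorphism by its intersection form.
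\end{proof}

The first three of these occur, as we will see in the next section. We do not know whether the last one does.

\begin{cor}
If the dual complex $\Delta$ of a degeneration is a closed PL manifold with finite fundamental group, then its universal cover satisfies the conclusion of Theorem~\ref{thm:main}. In particular $H^*(\Delta,\QQ)$ is the algebra of invariants of a finite group acting on the cohomology of a product of spheres and complex projective spaces.
\end{cor}
\begin{proof}
We may replace $\OO$ by its completion. Gluing copies of the $X_v$ according to the universal cover $\tilde\Delta$ gives a connected finite \'etale cover of the special fiber. Since $\CX$ is proper over a complete local ring, this extends to a finite \'etale cover of $\CX$. The cover is a degeneration with dual complex $\tilde\Delta$, so Theorem~\ref{thm:main} applies to it.
\end{proof}

\section{Products of Spheres and Projective Spaces}

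It remains to see that every product in Theorem~\ref{thm:main} occurs. We obtain them all as quotients of tori. In this section $\OO$ is the local ring of a smooth complex curve at a point. Let $T=\RR/4\ZZ$, and let $B_d$ be the group of signed permutations of $d$ letters, acting on $T^d$.

\begin{prop}\label{prop:quotient}
For every subgroup $G$ of $B_d$, there is a degeneration whose dual complex is PL homeomorphic to $T^d/G$.
\end{prop}
\begin{proof}
Choose $\OO$ and a relatively minimal elliptic fibration $\CE$ over $\OO$ with a section and with special fiber of type $I_4$. Its dual complex is $T$, with vertices at the integers, and inversion on $\CE$ acts on $T$ by $x\mapsto -x$. The $d$-fold fiber product $\CE^d$ over $\OO$ is toroidal, and its polyhedral complex is the decomposition of $T^d$ into unit cubes. The group $B_d$ acts on both.

Let $c:T\rightarrow[0,1]$ be the distance to the nearest even integer. On each cube, the function
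$$\sum_{i<j}|c(x_i)-c(x_j)|$$
is convex and piecewise integral affine. Its domains of linearity are the $d!$ simplices obtained by ordering the numbers $c(x_i)$, and these are unimodular. By \cite[Ch.~II]{KKMS}, the resulting triangulation of $T^d$ defines a projective toroidal modification $\CY$ of $\CE^d$, which is a degeneration having this triangulation as its dual complex. The triangulation is $B_d$-invariant, so $B_d$ acts on $\CY$. The invariant function $\sum_i c(x_i)$ takes distinct values at the vertices of any simplex. It follows that distinct components of the special fiber in the same orbit are disjoint, and that the stabilizer of a simplex fixes it pointwise.

By the construction of Godeaux and Serre \cite{Se}, there is a smooth connected complex projective variety $Y$ on which $G$ acts freely. Set
$$\CX=(\CY\times_{\CC}Y)/G.$$
The diagonal action is free, so the quotient map is \'etale. Hence $\CX$ is regular and projective, and its special fiber is reduced with normal crossings. By the previous paragraph, each component of this fiber is the quotient of a component upstairs by its stabilizer, and is therefore smooth. The strata of $\CX$ correspond to the $G$-orbits of strata of $\CY$. Thus $\CX$ is a degeneration with dual complex $T^d/G$.
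\end{proof}

\begin{thm}\label{thm:realize}
For all integers $k_i\geq 2$ and $m_j\geq 1$, there is a degeneration whose dual complex is a PL manifold homeomorphic to
$$S^{k_1}\times\dots\times S^{k_a}\times\CC\PP^{m_1}\times\dots\times\CC\PP^{m_b}.$$
\end{thm}
\begin{proof}
The class of spaces $T^d/G$ is closed under products, so by Proposition~\ref{prop:quotient} it suffices to treat a single factor.

Let $E_k\subset B_k$ be the group of sign changes in an even number of coordinates. The quotient of $T^k$ by all sign changes is the cube $[0,2]^k$. The quotient $T^k/E_k$ consists of two copies of this cube glued along their boundaries, and so is a PL $k$-sphere.

Next let $G\subset B_{2m}$ be the wreath product of $E_2$ with the symmetric group $S_m$. Then $T^{2m}/G$ is the symmetric power $(S^2)^m/S_m$, which is homeomorphic to $\CC\PP^m$. In PL charts it is locally a product of quotients $(\RR^2)^j/S_j$. A transposition fixes a subspace of codimension two in $(\RR^2)^j$. By a theorem of Lange \cite{La}, the quotient of a Euclidean space by a finite orthogonal group generated by such elements is a PL manifold. This completes the proof.
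\end{proof}

\begin{rem}
Proposition~\ref{prop:quotient} also shows that $T^4/\{\pm1\}$ is a dual complex. This space is a simply connected rational homology manifold with $b_2=6$. Thus, although the conclusion of Theorem~\ref{thm:main} is rational, the theorem is false for rational homology manifolds. Here the holonomy $-1$ comes from the links of the sixteen singular points, and not from meridians.
\end{rem}

\end{document}
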